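\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\etac}{\eta_{\mathrm c}}

\title{Wetting of the harmonic crystal: sharp pathwise estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gaussian interface above a hard wall with a $\delta$-pinning reward $\eta$, in dimension $d\ge2$. We bound its height and upper tail with optimal constants, and prove matching lower bounds as the wetting transition is approached. For $d\ge3$, the interface is exponentially close to a free field at height $g/\eta$, where $g$ is the variance of the free field. The free energy $f$ is then equivalent to $(2\pi g^3)^{-1/2}\eta^3e^{-g/2\eta^2}$, which proves a conjecture of Giacomin and Lacoin. For $d=2$, the height is asymptotically normal with mean $\sqrt{2/\pi}\,|\log f|$ and variance $|\log f|/\pi$. The proofs rest on a one-sided integration by parts inequality.
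\end{abstract}

\section{Introduction and results}

\subsection{The model}
Let $d\ge2$, and let $V\not\equiv0$ be even and convex with $V(0)=0$. For a finite set $\Lambda\subset\Z^d$ and $\lambda,\eta\ge0$, consider the following probability measure on fields $\varphi$ vanishing outside $\Lambda$:
\[
\mu_{\Lambda;\lambda,\eta}(\dd\varphi)=\frac1{Z_{\Lambda;\lambda,\eta}}
\exp\Big[-\frac1{4d}\sum_{x\sim y}(\varphi_x-\varphi_y)^2-\lambda\sum_{x\in\Lambda}V(\varphi_x)\Big]
\prod_{x\in\Lambda}\big(\one_{\varphi_x>0}\,\dd\varphi_x+\eta\,\delta_0(\dd\varphi_x)\big).
\]
Each edge is counted once, and we write $\mu(F)$ for expectations. The field describes an interface above a hard wall. Each contact with the wall earns the reward $\eta$, and $\lambda$ measures the distance from phase coexistence.

Without wall, reward and potential, $\varphi$ is the free field. Its covariance is the Green function $G_\Lambda$ of simple random walk. We set
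\[
g=2/\pi\quad(d=2),\qquad g=G(0,0),\ \text{ where } G=G_{\Z^d}\quad(d\ge3).
\]
The free energy, taken along cubes, and the wetting point are
\[
f(\lambda,\eta)=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\log\frac{Z_{\Lambda;\lambda,\eta}}{Z_{\Lambda;\lambda,0}},\qquad f(\eta)=f(0,\eta),\qquad \etac=\inf\{\eta:f(\eta)>0\}.
\]
In the partial wetting regime $\eta>\etac$, the measures $\mu_{\Lambda;0,\eta}$ increase with $\Lambda$ to a translation invariant Gibbs measure $\mu_\eta$. Its mean height and contact density are $h(\eta)=\mu_\eta(\varphi_0)$ and $\rho(\eta)=\mu_\eta(\varphi_0=0)$.

\subsection{Earlier results}

\subsubsection{Hard wall without pinning}
For $\lambda=\eta=0$, the wall repels the interface in a box of side $L$ to height $2\sqrt{g\log L}$ when $d\ge3$ \cite{BDZ95}, and to height $2\sqrt g\log L$ when $d=2$ \cite{BDG}. For $d\ge3$ the recentred field converges to the free field \cite{DG}. For $d=2$ the second-order term of the height was recently found in \cite{FLM}.

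\subsubsection{The wetting transition}
One has $\etac>0$ for $d=2$ \cite{CV} and $\etac=0$ for $d\ge3$ \cite{BDZ00}; see also \cite{CM}. For $d\ge3$, Giacomin and Lacoin \cite{GL} found the leading asymptotics of the logarithm of the free energy when the reward is a square well. For the present model their one-site computation led them to conjecture that
\begin{equation}\label{conj}
f(\eta)=\exp\big(-(g+o(1))/2\eta^2\big),\qquad\eta\downarrow0 .
\end{equation}
They observed that their method gives the upper bound, while the lower bound obtainable from \cite{BDZ00} has a larger power of $1/\eta$ in the exponent.

\subsubsection{The height in the partial wetting regime}
Our starting point is the work of Velenik \cite{V}. Write $f=f(\lambda,\eta)$. For $\eta-\etac$ and $\lambda$ positive and small, and $K$ large, he proved in cubes that
\begin{align*}
\mu_{\Lambda;\lambda,\eta}(\varphi_0\ge K|\log f|)&\le C\exp\big(-cK^2|\log f|^2/(\log K+|\log f|)\big)&&(d=2),\\
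\mu_{\Lambda;\lambda,\eta}(\varphi_0\ge K|\log f|^{1/2})&\le C\exp\big(-cK^2|\log f|\big)&&(d\ge3),
\end{align*}
with unspecified constants. Hence $h(\eta)$ is $O(|\log f(\eta)|)$, respectively $O(|\log f(\eta)|^{1/2})$. He also proved lower bounds of this form, with $f(\gamma\eta)$ in place of $f(\eta)$ for fixed $\gamma>1$. For $d=2$ these remain bounded as $\eta\downarrow\etac$. He asked whether $\gamma$ can be removed, and how the height and the free energy depend on $\eta$.

\subsection{New results}
The first theorem is the sharp form of Velenik's upper bounds.

\begin{theorem}\label{thm1}
Let $\Lambda\ni0$ be finite, $\lambda\ge0$ and $\eta>0$. Write $\mu=\mu_{\Lambda;\lambda,\eta}$ and $f=f(\lambda,\eta)$.

\textup{(a)} Let $d=2$, $f>0$ and $T=\max\{1,\log(1/f)\}$. There is an absolute constant $C$ such that $\mu(\varphi_0)\le\sqrt g\,T+C$ and
\[
\mu\Big(\varphi_0\ge\sqrt g\,T+\sqrt{gu(T+\log u)}+C\sqrt u\Big)\le4e^{-u}\qquad\text{for all }u\ge1 .
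\]

\textup{(b)} Let $d\ge3$ and $h^*=\min\big\{g/\eta,\ \sqrt{2g|\log(1-e^{-f})|}\,\big\}$. Then $\mu(\varphi_0)\le h^*$ and
\[
\mu(\varphi_0\ge h^*+x)\le e^{-x^2/2g}\qquad\text{for all }x\ge0 .
\]
\end{theorem}

The next two theorems show that, at $\lambda=0$, the centring and the tail are both optimal. We write $\cN$ for a standard normal variable.

\begin{theorem}\label{thm2}
Let $d\ge3$. There is $c>0$ such that the following hold for small $\eta>0$, with $\varepsilon=e^{-c/\eta^2}$.

\textup{(a)} $g/\eta-\varepsilon\le h(\eta)\le g/\eta$.

\textup{(b)} On the ball of radius $1/\varepsilon$, the total variation distance between $\mu_\eta$ and the free field on $\Z^d$ with mean $g/\eta$ is at most $\varepsilon$.

\textup{(c)} $\mu_\eta(\varphi_0\ge g/\eta+x)\ge\frac12P(\sqrt{g-\varepsilon}\,\cN\ge x+\varepsilon)$ for all $x\ge0$.

\textup{(d)} The contact density and the free energy satisfy
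\[
\rho(\eta)=(1+O(\varepsilon))\frac{\eta\,e^{-g/2\eta^2}}{\sqrt{2\pi g}},\qquad
f(\eta)=(1+O(\varepsilon))\int_0^\eta\frac{e^{-g/2s^2}}{\sqrt{2\pi g}}\,\dd s\ \sim\ \frac{\eta^3e^{-g/2\eta^2}}{\sqrt{2\pi g^3}} .
\]
\end{theorem}

\begin{remark}
Part (d) proves \eqref{conj}. With (a), it gives $h(\eta)=\sqrt{2g|\log f(\eta)|}+O(\eta|\log\eta|)$, and the critical exponent of the height equals $1$. In particular, the bounds $f\ge c_1e^{-c_2/\eta}$ and $h\le c_3\eta^{-1/2}$, stated in a remark of the arXiv version of \cite{V}, need to be corrected.
\end{remark}

\begin{theorem}\label{thm3}
Let $d=2$ and $T=|\log f(\eta)|$. There is $C$ such that the following hold for all $\eta>\etac$ close enough to $\etac$.

\textup{(a)} $\sqrt g\,T-C\log T\le h(\eta)\le\sqrt g\,T+C$.

\textup{(b)} The $L^1$-Wasserstein distance between the law of $\varphi_0$ under $\mu_\eta$ and that of $\sqrt g\,T+\sqrt{gT/2}\,\cN$ is at most $C\log T$.

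\textup{(c)} For each $\epsilon\in(0,1)$ there is $u_0$ such that, if $T\ge u_0$ and $u\ge u_0$, then
\[
\mu_\eta\Big(\varphi_0\ge\sqrt g\,T+(1-\epsilon)\sqrt{gu(T+\log u)}\Big)\ge e^{-u}.
\]
\end{theorem}

\begin{remark}
Since $T\to\infty$ as $\eta\downarrow\etac$, part (b) is a central limit theorem for the height. Theorems \ref{thm2} and \ref{thm3} remove the factor $\gamma$ in every dimension.
\end{remark}

\subsection{Open problems}
\begin{itemize}
\item For $d=2$ we do not determine the height up to a constant: the bounds in Theorem \ref{thm3}(a) differ by a term of order $\log T$. We expect a negative correction of this order. Nor do we determine the dependence of $T$ on $\eta$.
\item The decay of covariances is not treated here.
\item We use the Gaussian form of the interaction throughout. It would be interesting to find the analogue of the bound $h\le g/\eta$ for other convex interactions.
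\end{itemize}

\section{Proofs}

Constants $c,C$ depend only on $d$ unless stated otherwise. Let $\cA=\{x:\varphi_x=0\}$ be the contact set. Put
\[
\bar\varphi_x=\frac1{2d}\sum_{y\sim x}\varphi_y,\qquad \Delta\varphi_x=\bar\varphi_x-\varphi_x,\qquad \cE(\psi)=(\psi,-\Delta\psi).
\]
Let $B_r=\{|z|<r\}$ and $g_r=G_{B_r}(0,0)$. Let $S_r=S_r(\varphi)$ be the value at $0$ of the harmonic extension of $\varphi$ from the outer boundary $\partial B_r$. Then
\begin{equation}\label{green}
\varphi_0-S_r=\sum_zG_{B_r}(0,z)(-\Delta\varphi)_z .
\end{equation}

We use the following standard estimates \cite[Chapters 4 and 6]{LL}. For $d\ge3$, $G(0,z)\le C|z|^{2-d}$ and $g-g_r\le Cr^{2-d}$. For $d=2$, the potential kernel is $a(z)=g\log|z|+\mathrm{const}+O(|z|^{-2})$, and $G_{B_r}(0,z)=g\log(r/(1\vee|z|))+O(1)$ in $B_r$. Each site of $\partial B_r$ then has harmonic measure at most $C/r$ from $0$. A nonnegative harmonic function $H$ on $B_r$ has gradient at most $CH(0)/r$ on $B_{r/2}$; we call this Harnack's estimate.

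If $\phi$ is a free field and $\psi$ vanishes wherever $\phi$ is fixed, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{CM}
P(\phi\in E)\ge P(\phi+\psi\in E)^2e^{-\cE(\psi)} .
\end{equation}
The laws of $\phi$ and $\phi+\psi$ are within total variation distance $\cE(\psi)^{1/2}$.

Our measures satisfy the FKG inequality, also after conditioning on some heights. They are stochastically increasing in $\Lambda$ and in the boundary condition, and decreasing in $\lambda$ and in the reward at each site.

For $\lambda>0$, let $\pi=\pi_{L;\lambda,\eta}$ be the corresponding measure on the torus of even side $L$. It dominates $\mu_{\Lambda;\lambda,\eta}$ when $L$ is large. By \cite[Lemma 1]{V}, $f(\lambda,\eta)$ is nondecreasing in $\lambda$, and for $\lambda>0$ it is also the limit of the torus free energies. It is convex in $\log\eta$, hence continuous. Gaussian domination \cite{FSS}, which holds for any finite single-site measure, states that
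\begin{equation}\label{GD}
\pi\big(e^{(-\Delta\psi,\varphi)}\big)\le e^{\cE(\psi)/2}\qquad\text{for all }\psi .
\end{equation}
For $d=2$ and finitely supported $\kappa$ of sum zero, it follows that
\begin{equation}\label{GD2}
\limsup_{L\to\infty}\pi\big(e^{(\kappa,\varphi)}\big)\le e^{v(\kappa)/2},\qquad v(\kappa)=-\sum_{x,y}\kappa_x\kappa_y\,a(x-y).
\end{equation}

The first lemma replaces the chessboard estimates of \cite{BB,V}. Its proof is that of Shearer's inequality \cite{CGFS}.

\begin{lemma}\label{holes}
For $b\ge0$ and any set $J$ of sites, $\pi(b^{|\cA\cap J|})\le\pi(b^{|\cA|})^{|J|/L^d}$. In particular,
\[
\limsup_{L\to\infty}\pi(\cA\cap J=\emptyset)\le e^{-f(\lambda,\eta)|J|}.
\]
\end{lemma}

\begin{proof}
Let $\gamma(J)=\log\pi(b^{|\cA\cap J|})$. For $x\notin J$, we have $\gamma(J\cup\{x\})-\gamma(J)=\log(1+(b-1)p)$, where $p$ is the contact probability at $x$ when the reward on $J$ is $b\eta$. By FKG this increment increases with $J$, whether $b>1$ or $b<1$.

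Order the torus, and let $\gamma_x$ be the increment at $x$ given all earlier sites. Then $\gamma(J)=\gamma(J+y)\le\sum_{x\in J+y}\gamma_x$ for every $y$. Averaging over $y$ proves the first claim. The second is the case $b=0$.
\end{proof}

The second lemma is our main tool. Define
\[
\Phi_z=\one_{\varphi_z=0}(\bar\varphi_z-1/\eta)+\lambda V'(\varphi_z)\one_{\varphi_z>0}.
\]
Test functions $F$ are locally Lipschitz. Together with their gradients, they are bounded in the case of the torus and of at most exponential growth otherwise.

\begin{lemma}\label{ibp}
Let $\eta>0$, let $\mu$ be $\pi$ or $\mu_{\Lambda;\lambda,\eta}$, and let $z$ be a site of the torus or of $\Lambda$. Then
\begin{equation}\label{IBP}
\mu\big(F\,(-\Delta\varphi)_z\big)=\mu(\partial_zF;\varphi_z>0)-\mu(F\,\Phi_z).
\end{equation}
Moreover, $q_z:=\mu(\bar\varphi_z\mid\varphi_z=0)\le1/\eta$. For increasing $F$, we have $\Cov(F,\Phi_z)\ge0$ and
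\begin{equation}\label{oneside}
\Cov\big(F,(-\Delta\varphi)_z\big)\le\mu(\partial_zF;\varphi_z>0).
\end{equation}
\end{lemma}

\begin{proof}
Integrate by parts in $\varphi_z$ over $(0,\infty)$. The boundary term is $\eta^{-1}\mu(F;\varphi_z=0)$. On $\{\varphi_z=0\}$ we have $(-\Delta\varphi)_z=-\bar\varphi_z$, and \eqref{IBP} follows.

On the torus, $F=1$ and translation invariance give
\begin{equation}\label{balance}
\pi(\varphi_z=0)\,(1/\eta-q_z)=\lambda\,\pi(V'(\varphi_z);\varphi_z>0)\ge0 .
\end{equation}
Thus $q_z\le1/\eta$. By FKG the same holds for $\mu_{\Lambda;\lambda,\eta}$ when $\lambda>0$, and then for $\lambda=0$ by continuity.

Let $F$ be increasing. FKG for $\mu(\,\cdot\mid\varphi_z=0)$ gives
\[
\Cov\big(F,\one_{\varphi_z=0}(\bar\varphi_z-1/\eta)\big)\ge\mu(\varphi_z=0)\,(q_z-1/\eta)\,\big(\mu(F\mid\varphi_z=0)-\mu(F)\big)\ge0,
\]
since the last two factors are nonpositive. The remaining term of $\Phi_z$ is increasing. Hence $\Cov(F,\Phi_z)\ge0$, and \eqref{oneside} follows from \eqref{IBP}.
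\end{proof}

For $\mu=\mu_{\Lambda;\lambda,\eta}$, summing \eqref{oneside} against the Green function yields
\[
\Cov(F,\varphi_y)\le\sum_zG_\Lambda(y,z)\,\mu(\partial_zF;\varphi_z>0)\qquad\text{for increasing }F .
\]
This has two consequences. First, let $M=(\kappa,\varphi)$ with $\kappa\ge0$. Take $F=\operatorname{sgn}(u)e^{uM}$ and integrate in $u$ (Herbst's argument). We get
\begin{equation}\label{subG}
\mu\big(e^{u(M-\mu(M))}\big)\le e^{u^2(\kappa,G_\Lambda\kappa)/2}\qquad(u\in\mathbb R).
\end{equation}
Second, let $F=\min(1,\varphi_0/\epsilon)$ with $\epsilon\downarrow0$. The density of $\varphi_0$ at $0+$ is $\mu(\varphi_0=0)/\eta$, so
\begin{equation}\label{drop}
0\le\mu(\varphi_y)-\mu(\varphi_y\mid\varphi_0=0)\le G_\Lambda(0,y)/\eta .
\end{equation}

\subsection{Upper bound on the height: proof of Theorem \ref{thm1}}
We only use lower bounds on $f$, and $f(\lambda,\eta)\ge f(0,\eta)$. So we may assume $\lambda>0$ and recover $\lambda=0$ as a limit.

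\subsubsection{The two-dimensional case}
For the rest of the paper, set
\[
\alpha=2\sqrt g,\qquad\theta=2/\sqrt g,\qquad\text{so that }\alpha=g\theta\text{ and }\alpha\theta=g\theta^2=4 .
\]
Let $\ell=\lceil2e^{T/2}\rceil$ and $n\ge1$. Consider the $4n^2$ blocks $Q_i=2\ell i+\{0,\dots,\ell-1\}^2$, $i\in\{1,\dots,2n\}^2$. Let $M_i$ be the average of $\varphi$ on $Q_i$, and $\bar M_n$ the average of the $M_i$. For a set $I$ of $2n^2$ indices, let $M_I$ be the average of $M_i$ over $I$.

We identify linear forms with their coefficients. If $p\le CR^{-2}$ is a probability on $B_R$, then $\sum_yp(y)a(x-y)=g\log R+O(1)$ for $x\in B_R$. Therefore
\[
v(\varphi_0-\bar M_n)\le g\log(n\ell)+C,\qquad v(\bar M_n-M_I)\le C,\qquad v(\bar M_1-\bar M_n)\le C\log(2n).
\]
For $i\ne j$, the oscillation of $a$ on $Q_i-Q_j$ is at most $C/|i-j|$. Hence, for any choice of $x_i\in Q_i$,
\[
v\Big(\sum_{i\in I}(M_i-\varphi_{x_i})\Big)\le|I|\,(g\log\ell+Cn).
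\]
As $L\to\infty$, each of the following statements fails with $\pi$-probability at most $e^{-n^2}$.
\begin{enumerate}
\item At least half of the blocks contain a contact. By Lemma \ref{holes}, the failure probability is at most $2^{4n^2}e^{-8n^2}$.
\item For all $I$ and all $x_i\in Q_i$, we have $|I|^{-1}\sum_{i\in I}(M_i-\varphi_{x_i})\le\alpha\log\ell+Cn$. For large $C$, Chernoff's bound with parameter $\theta$ and \eqref{GD2} bound the failure probability of one choice by $\ell^{-2|I|}e^{-10|I|}$. There are at most $2^{4n^2}\ell^{2|I|}$ choices.
\item For all $I$, we have $\bar M_n-M_I\le Cn$. This follows from \eqref{GD2} and a union bound.
\end{enumerate}
If all three hold, choose the $x_i$ to be contacts. This gives $\bar M_n\le\sqrt g\,T+Cn$.

Now take $n=\lceil\sqrt u\rceil$. By \eqref{GD2}, $\varphi_0-\bar M_n\le\sqrt{2u(g\log(n\ell)+C)}$ except with probability $e^{-u}$. Since $2\log(n\ell)\le T+\log u+C$ and $\pi$ dominates $\mu$, the tail bound follows.

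In the same way, $\mu(\bar M_1\ge\sqrt g\,T+Cn\sqrt{\log2n})\le4e^{-n^2}$ for all $n$. So $\mu(\bar M_1)\le\sqrt g\,T+C$ for every $\Lambda$. By monotonicity in the domain, $\mu(\varphi_0)\le\mu_{\Lambda';\lambda,\eta}(\bar M_1)$ for $\Lambda'$ large enough. This proves (a).

\subsubsection{Dimension 3 and higher}
Let $m=\mu(\varphi_0)$. Taking $y=0$ in \eqref{drop} gives $m\le g/\eta$. Lemma \ref{holes} with $J=\{0\}$, FKG and \eqref{subG} give
\[
1-e^{-f}\le\mu(\varphi_0=0)\le e^{-m^2/2g}.
\]
Thus $m\le h^*$, and the tail bound follows from \eqref{subG}.\qed

\subsection{Lower bound in dimension 3 and higher: proof of Theorem \ref{thm2}}
Write $\mu=\mu_\eta$, $h=h(\eta)$, $\rho=\rho(\eta)$ and $\mu_0=\mu(\,\cdot\mid\varphi_0=0)$. The measure $\mu_0$ is the limit of $\mu_{\Lambda\setminus\{0\};0,\eta}$. By Theorem \ref{thm1}, Lemma \ref{ibp}, \eqref{subG} and \eqref{drop} pass to the limit for local functions. In this proof $\varepsilon=e^{-c/\eta^2}$, where $c>0$ may decrease from line to line.

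\medskip\noindent\emph{Contacts are isolated.}
Translation invariance and \eqref{IBP} give $\mu(\Phi_z)=0$, that is, $\mu_0(\bar\varphi_0)=1/\eta$. In particular $h\ge1/\eta$.

Let $w(y)=h-\mu_0(\varphi_y)$. By \eqref{drop}, $0\le w\le G(0,\cdot)/\eta$. For $y\ne0$, Lemma \ref{ibp} gives $\Delta w(y)=-\mu_0(\Phi_y)\ge0$. The maximum principle now yields $w\le hG(0,\cdot)/g$. Since $G(0,y)\le g-1$ for $y\ne0$, we obtain $\mu_0(\varphi_y)\ge h/g\ge1/(g\eta)$. So, by \eqref{subG},
\begin{equation}\label{isolated}
\mu_0(\varphi_y=0)\le\exp\big(-1/(2g^3\eta^2)\big)\qquad(y\ne0).
\end{equation}

\medskip\noindent\emph{An equation for the law of $\varphi_0$.}
Let $R=\exp(1/(8dg^3\eta^2))$, so that $g-g_R\le\varepsilon$. Let $\nu$ be the continuous density of $\varphi_0$ on $(0,\infty)$; it satisfies $\nu(0)=\rho/\eta$. For $x\ge0$ put
\[
N(x)=\mu(\varphi_0\le x),\qquad\Theta(x)=\mu(h-\varphi_0;\varphi_0\le x).
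\]
Apply \eqref{IBP} to approximations of $F=\one_{\varphi_0>x}$, and sum using \eqref{green}:
\[
\Theta(x)=g_R\,\nu(x)+\Cov(F,S_R)-\sum_zG_{B_R}(0,z)\Cov(F,\Phi_z).
\]
The measure $\mu(\,\cdot\mid\varphi_0\le x)$ lies stochastically between $\mu_0$ and $\mu$. Therefore
\[
0\le\Cov(F,S_R)\le N(x)\max_{\partial B_R}w\le CN(x)R^{2-d}/\eta .
\]
Also $\Cov(F,\Phi_0)=0$, while for $z\ne0$,
\[
0\le\Cov(F,\Phi_z)=-\mu(\Phi_z;\varphi_0\le x)\le N(x)\,\mu_0(\varphi_z=0)/\eta .
\]
Using \eqref{isolated} and $\sum_zG_{B_R}(0,z)\le CR^2$, we conclude that
\begin{equation}\label{stein}
|\Theta(x)-g_R\,\nu(x)|\le\varepsilon N(x)\qquad(x\ge0).
\end{equation}
At $x=0$ this reads $|\rho h-g_R\rho/\eta|\le\varepsilon\rho$. With Theorem \ref{thm1}, this proves (a).

\medskip\noindent\emph{Comparison with the free field.}
Let $H$ be the harmonic extension of $\varphi$ from $\partial B_R$. By \eqref{subG}, $H_z-h$ is centred and sub-Gaussian with variance parameter $g-G_{B_R}(z,z)$. This parameter is at most $CR^{2-d}$ on $B_{R/2}$.

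Given the boundary values, $\mu$ conditioned to have no contact in $B_R$ coincides with the free field of mean $H$ conditioned to be positive. Averaged over the boundary values, each of these conditions fails with probability at most $|B_R|e^{-h^2/2g}\le\varepsilon$. So, up to an error $2\varepsilon$ in total variation, $\varphi$ is $H$ plus an independent free field in $B_R$.

On $B_r$ with $r\le R/2$, replacing $H$ by $g/\eta$ costs at most
\[
C\Big(\sum_{z\in B_r}\mu\big((H_z-g/\eta)^2\big)\Big)^{1/2}\le Cr^{d/2}(R^{1-d/2}+\varepsilon).
\]
The same estimate holds for the free field on $\Z^d$ with mean $g/\eta$. This proves (b).

With probability at least $1/2$, there is no contact in $B_R$ and $H_0\ge g/\eta-\varepsilon$. Conditionally on this event and on $H$, FKG shows that $\varphi_0$ dominates $H_0+\sqrt{g_R}\,\cN$. This proves (c).

\medskip\noindent\emph{The free energy.}
For $0<x<h$, we have $\Theta'(x)=(h-x)\nu(x)$ and $\Theta(x)\ge(h-x)N(x)$. So \eqref{stein} gives $(\log\Theta)'(x)=(h-x)/g_R+O(\varepsilon)$. Integrating,
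\[
\rho h=\Theta(0)=\Theta(h)\exp\big(-h^2/2g_R+O(\varepsilon h)\big).
\]
By (a), (b) and \eqref{subG}, $\Theta(h)=\frac12\mu(|\varphi_0-h|)=\sqrt{g/2\pi}+O(\varepsilon)$. This gives the formula for $\rho$.

Finally, $\eta\,\partial_\eta\log Z_{\Lambda;0,\eta}$ is the expected number of contacts, and each contact probability is at most $\eta$. Dominated convergence gives $f(\eta)=\int_0^\eta\rho(s)\,\dd s/s$, and (d) follows.\qed

\subsection{Lower bound in dimension 2: proof of Theorem \ref{thm3}}
We need two estimates, both proved below. The first is a form of entropic repulsion; sharper results on the mean are in \cite{FLM}.

\begin{lemma}\label{repulsion}
There are $b(r)=\alpha\log r-C\log\log r$ and $\sigma^2(r)=g\log r+O(\log\log r)$ such that, for large $r$ and all $x$,
\[
\mu_{B_r;0,0}(\varphi_0\ge x)\ge\big(1-(\log r)^{-2}\big)\,P\big(b(r)+\sigma(r)\cN\ge x\big).
\]
In particular, $\mu_{B_r;0,0}(\varphi_0)\ge b(r)-1$.
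\end{lemma}

\begin{proposition}\label{density}
There is $C$ such that $\rho(\eta)\le f(\eta)|\log f(\eta)|^C$ for all $\eta>\etac$ close enough to $\etac$.
\end{proposition}

To deduce the theorem, let $u\ge1$ and $r=\sqrt u\,e^{T/2}T^{-C'}$ with $C'$ large. By FKG and the proposition,
\[
\mu_\eta(\cA\cap B_r=\emptyset)\ge(1-\rho(\eta))^{|B_r|}\ge e^{-u/T^2}.
\]
Conditioned on this event, $\mu_\eta$ dominates $\mu_{B_r;0,0}$. With $\Xi=b(r)+\sigma(r)\cN$, we get
\begin{equation}\label{dom}
\mu_\eta(\varphi_0\ge x)\ge e^{-Cu/T^2}P(\Xi\ge x)\qquad\text{for all }x .
\end{equation}
Here $b(r)\ge\sqrt g\,T-C\log T$ and $\sigma^2(r)=\frac g2(T+\log u)(1+O(T^{-1}\log T))$. Part (c) follows from the Gaussian tail asymptotics.

Now take $u=1$. Integrating \eqref{dom} gives the lower bound in (a); the upper bound is in Theorem \ref{thm1}. The Wasserstein distance between $\varphi_0$ and $\Xi$ equals
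\[
h(\eta)-b(r)+2\int\big(P(\Xi\ge x)-\mu_\eta(\varphi_0\ge x)\big)_+\dd x .
\]
By (a) and \eqref{dom}, this is at most $C\log T$, which proves (b).

\subsubsection{Proof of Lemma \ref{repulsion}}
The argument follows the approach of \cite{BDG}. Let $\tau=\log r$. Let $\phi$ be the free field in $B_{r/2}$, and $\Omega=\{\phi>0\text{ on }B_{r/4}\}$. Applying \eqref{CM} to $10\tau$ times a cutoff function gives $P(\Omega)\ge e^{-C\tau^2}$. By FKG, $\varphi_0$ under $\mu_{B_r;0,0}$ dominates $\phi_z$ under $P(\,\cdot\mid\Omega)$, for each $z\in B_{r/4}$.

Choose at least $\tau^5$ balls of radius $r'=r/\tau^3$, with centres $z_i$ and with disjoint closures in $B_{r/4}$. Write $\phi=H+\sum_i\phi^i$, where the $\phi^i$ are independent free fields in the balls and $H$ is harmonic in each ball. On $\Omega$ we have $H\ge0$ in the balls.

Call ball $i$ \emph{low} if $H\ge0$ in it and $H_{z_i}\le b(r)$. By Harnack's estimate, $H\le b(r)+C$ on a central square of a low ball, of dyadic side comparable to $r'/\tau$.

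The maximum of the free field in a square of side $n$, centred by $\alpha\log n-\frac34\sqrt g\log\log n$, is tight \cite{BZ}. On the central square, $\phi^i$ is such a field plus an independent symmetric one. If the constant in $b(r)$ is large, it follows that each low ball contains a negative height with conditional probability at least $1/3$, independently given $H$. Thus
\[
P(\text{at least $j$ low balls}\mid\Omega)\le e^{C\tau^2}(2/3)^j .
\]
So the expected number of low balls given $\Omega$ is at most $C\tau^2$, and some ball $i$ is low with conditional probability at most $\tau^{-2}$. Given $H$ and $\Omega$, the variable $\phi^i_{z_i}$ dominates $\sqrt{g_{r'}}\,\cN$ by FKG. Take $\sigma^2(r)=g_{r'}$.\qed

\subsubsection{Proof of Proposition \ref{density}}
Take $V(x)=|x|$, $\epsilon=1/20$, $A=4200$, and a large absolute constant $K_0$. Define $t$ by $f(\eta)=e^{-2t}$, and set
\[
K=K_0\log t,\quad k=A^2K,\quad s=t-k,\quad R=e^t,\quad r=e^s,\quad\lambda=e^{-2t-K},\quad\delta=e^{-K},\quad\eta'=e^{-\delta}\eta .
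\]
Constants $c,C$ do not depend on $K_0$. Estimates hold for $t$ large enough, and then $L$ large enough. Recall that $\eta\ge\etac>0$.

Let $\pi$ and $\pi'$ be the torus measures with parameters $(\lambda,\eta)$ and $(\lambda,\eta')$. Let $\rho,\rho'$ be their contact densities, and $q,q'$ the means of $\bar\varphi_0$ given $\varphi_0=0$. We shall prove that
\begin{equation}\label{goal}
\rho\le e^{-2s+K}.
\end{equation}
This suffices. Indeed, for $\etac<\eta_0<\eta$, monotonicity of contact probabilities gives
\[
\rho(\eta_0)\log\frac\eta{\eta_0}\le f(\eta)-f(\eta_0)\le f(\lambda,\eta)-f(\lambda,\eta_0)\le\liminf_L\rho\,\log\frac\eta{\eta_0},
\]
and we may let $\eta\downarrow\eta_0$.

Suppose that \eqref{goal} fails. Then \eqref{balance} gives
\begin{equation}\label{qsmall}
q'-q\le1/\eta'-1/\eta+\lambda/\rho\le Ce^{-K}.
\end{equation}
We shall contradict this. Given a contact at $0$, the field on $\partial B_r$ is high under $\pi'$ with appreciable probability, and low under $\pi$. We show that $\bar\varphi_0$ feels this difference.

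\medskip\noindent\emph{Step 1: two estimates for $\pi'$.}
By \eqref{balance}, $\rho'\ge\lambda\eta'/(1+\lambda\eta')$. This holds for all values of the parameters, so $f(\lambda',\eta')\ge\log(1+\lambda'\eta')$ for all $\lambda'>0$. By Theorem \ref{thm1}, the mean height at $(\lambda',\eta')$ is then at most $C|\log\lambda'|$ for $\lambda'\le\lambda$. Integrating in $\lambda'$,
\[
f(\lambda,\eta)-f(\lambda,\eta')\le f(\eta)+C\lambda|\log\lambda|\le2e^{-2t}.
\]
Let $N=|\cA\cap B_{2R}|$. Lemma \ref{holes}, applied to $\pi'$ with $b=e^\delta$, yields
\begin{equation}\label{few}
\pi'(e^{\delta N})\le C .
\end{equation}

For decreasing $F$, \eqref{oneside} reads $\pi'(F(-\Delta\varphi)_z)\ge\pi'(\partial_zF)$. Apply this to $F_u=\exp(-\theta(u\varphi_0+(1-u)S_r))$ for $u\in[0,1]$. By \eqref{green}, $\partial_u\log\pi'(F_u)\le\theta^2ug_r$. Set
\[
X=S_r-\alpha s,\qquad W=\pi'(e^{-\theta X}).
\]
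Integrating in $u$ gives
\begin{equation}\label{W}
ce^{-2t-K}\le\rho'\le\pi'(e^{-\theta\varphi_0})\le e^{\theta^2g_r/2}\pi'(e^{-\theta S_r})\le Ce^{-2s}W .
\end{equation}

\medskip\noindent\emph{Step 2: the tilted field is often high.}
For $\vartheta\in[0,\theta]$, let $Q_\vartheta$ be the probability measure proportional to $e^{-(\theta-\vartheta)S_r}\pi'$. Write $Q=Q_0$. Since $S_r\ge0$, \eqref{W} gives $Q_\vartheta\le e^{5t}\pi'$. Hence $Q_\vartheta(N>6t/\delta)\le Ce^{-t}$ by \eqref{few}.

Let $r_*=R\delta/t^2$. When $N\le6t/\delta$, the sites of $\partial B_R$ within distance $r_*$ of a contact have harmonic measure at most $C/t$. For $y\in\partial B_R$, the ball $y+B_{r_*}$ misses $\partial B_r$. Given that it contains no contact, the mean of $\varphi_y$ is at least $b(r_*)-2$. This follows from FKG and Lemma \ref{repulsion}, because the linear potential lowers the field by at most $\lambda\sum_zG_{B_{r_*}}(0,z)\le1$. As $\alpha<1.6$, we obtain $Q_\vartheta(S_R)\ge\alpha t-1.9K$ for large $K_0$.

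Next, $S_r-S_R=\sum_z(G_{B_R}-G_{B_r})(0,z)(-\Delta\varphi)_z$, and the coefficients are nonnegative. The inequality for decreasing functions therefore gives $Q_\vartheta(S_r-S_R)\ge-(\theta-\vartheta)(g_R-g_r)$. With $\chi(\vartheta)=\log Q(e^{\vartheta X})$, we have shown that
\[
\chi'(\vartheta)=Q_\vartheta(X)\ge gk\vartheta-2K .
\]
Also $\chi(0)=0$, and $\chi(\theta)=-\log W\le2k+K+C$ by \eqref{W}. Integrating from both ends,
\[
\tfrac12gk\vartheta^2-2K\vartheta\le\chi(\vartheta)\le\tfrac12gk\vartheta^2+7K .
\]
At $\vartheta_0=13/A^2$ this gives $Q(e^{\vartheta_0X})\ge e^{2\vartheta_0K}$. It also gives $\chi(1/A)\le8K$, whence $Q(e^{\vartheta_0X};X>16AK)\le1$. For the event $E=\{K\le X\le16AK\}$, we conclude that
\begin{equation}\label{E}
Q(E)\ge e^{-16A\vartheta_0K}\big(e^{2\vartheta_0K}-e^{\vartheta_0K}-1\big)\ge e^{-\epsilon K}.
\end{equation}

\medskip\noindent\emph{Step 3: good boundary conditions.}
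Put $B=B_r$ and $\zeta=\varphi|_{\partial B}$. Let $\pi^\zeta$ be the conditional law in $B$ under $\pi'$. Set $\rho^\zeta=\pi^\zeta(\varphi_0=0)$ and $w(\zeta)=e^{-2s-\theta X}$. Let $\cG_0$ be the set of $\zeta\in E$ such that
\begin{equation}\label{good}
\pi^\zeta\big(\min\nolimits_B\varphi\le K/2\big)\le e^{-K},\qquad\rho^\zeta\le e^{2\epsilon K}w(\zeta),\qquad\max\zeta\le t^2 .
\end{equation}
Within $E$, each condition fails with $Q$-probability $o(e^{-\epsilon K})$. For the first, a union bound and \eqref{W} give
\begin{equation}\label{nolow}
Q\big(E,\ \min\nolimits_{B_{2r}}\varphi\le K/2\big)\le CW^{-1}e^{-\theta K}r^2e^{\theta K/2}\pi'(e^{-\theta\varphi_0})\le Ce^{-5K/4},
\end{equation}
and we apply Markov's inequality. For the second, $Q(\rho^\zeta/w)=e^{2s}\rho'/W\le C$. For the third, \eqref{GD2} gives $\pi'(\varphi_y-S_r\ge t^2/2)\le e^{-ct^3}$ for $y\in\partial B$, and $Q\le e^{5t}\pi'$.

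Choose $0\le\psi\le1$, equal to $1$ on $B\cup\partial B$ and to $0$ outside $B_{2r}$, with $\cE(\psi)\le C$. By \eqref{GD} and \eqref{W},
\[
Q\big(E,\ (-\Delta\psi,\varphi)>\epsilon K\big)\le W^{-1}e^{-cK^2}=o(e^{-\epsilon K}).
\]
So, by \eqref{E} and \eqref{nolow}, with $Q$-probability at least $\frac12e^{-\epsilon K}$ we have $\zeta\in\cG_0$, no contact in $B_{2r}$, and $(-\Delta\psi,\varphi)\le\epsilon K$. On this event, the map $\varphi\mapsto\varphi+\psi$ preserves the reference measure and multiplies the density of $Q$ by at least $ce^{-\epsilon K}$. Hence $\cG=\{\zeta+1:\zeta\in\cG_0\}$ satisfies
\begin{equation}\label{G}
Q(\cG)\ge ce^{-2\epsilon K}.
\end{equation}

\medskip\noindent\emph{Step 4: comparison with the free field in $B$.}
Fix $\zeta\in\cG_0$ and $\zeta\le\xi\le\zeta+1$. Let $\bP^\xi$ be the free field in $B$ with boundary condition $\xi$ and potential $\lambda\sum_z\varphi_z$. Its mean is within $1$ of the harmonic extension of $\xi$. The density $p^\xi$ of $\varphi_0$ at $0$ is therefore comparable to $t^{-1/2}w(\zeta)$.

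A subscript $0$ denotes conditioning on $\varphi_0=0$. On positive configurations, $\pi^\xi=\bP^\xi/Z^\xi$ for a constant $Z^\xi$. On configurations positive in $B\setminus\{0\}$, likewise $\pi_0^\xi=\bP_0^\xi/Z_0^\xi$. These constants satisfy
\begin{equation}\label{ratio}
\rho^\xi=\eta'p^\xi Z_0^\xi/Z^\xi .
\end{equation}

By Pr\'ekopa's theorem, $\Gamma(y)=-\log\bP^\zeta(\min_B\varphi>y)$ is convex. The first condition in \eqref{good} gives $\Gamma(K/2)-\Gamma(0)\le2e^{-K}$. A union bound gives $\Gamma(-Ct)\le e^{-t}$. By convexity, $\Gamma(K/2)\le Cte^{-K}$, and so
\begin{equation}\label{margin}
\bP^\xi\big(\min\nolimits_B\varphi\le K/2\big)\le Cte^{-K}.
\end{equation}
Together with \eqref{good} and FKG, this shows that $\frac12\le Z^\xi\le2$. Since $\rho^\xi\le\rho^\zeta$, \eqref{ratio} yields
\begin{equation}\label{Z0}
Z_0^\xi\le Ct^{1/2}e^{2\epsilon K}.
\end{equation}

We now use duplicated variables, as in \cite{Le,Sh}. Let $\zeta\le\xi''\le\xi'\le\zeta+1$. Take independent fields $\varphi',\varphi''$ with laws $\pi_0^{\xi'},\pi_0^{\xi''}$, or with laws $\bP_0^{\xi'},\bP_0^{\xi''}$. Put
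\[
\Sigma=\tfrac12(\varphi'+\varphi''),\qquad D=\varphi'-\varphi''.
\]
Given $\Sigma$ and $|D|$, the signs of $D$ form a ferromagnetic Ising model with nonnegative boundary fields. This Ising model depends only on $|D|$, and it is the same in both cases. So the conditional mean of $\bar D_0$ is the same function $Y=Y(|D|)$ in both cases, and $Y\ge0$ by Griffiths' inequality.

Write $\bP$ and $\bE$ for the Gaussian case. Let $\Omega=\{\Sigma>|D|/2\text{ on }B\setminus\{0\}\}$ be the event that both fields are positive. The next lemma is proved at the end.

\begin{lemma}\label{gauss}
If $S_r(\xi'-\xi'')\ge t^{-2}$, then $\bE(Y;\Omega)\ge t^{-C}$.
\end{lemma}

Let $q^\xi=\pi_0^\xi(\bar\varphi_0)$, which is increasing in $\xi$. Since $Y\ge0$, Lemma \ref{gauss} and \eqref{Z0} give, under the hypothesis of the lemma,
\begin{equation}\label{sens}
q^{\xi'}-q^{\xi''}\ge\frac{\bE(Y;\Omega)}{Z_0^{\xi'}Z_0^{\xi''}}\ge t^{-C}e^{-4\epsilon K}.
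\end{equation}
Also $\bE(Y^2)\le\bE(\bar D_0^2)\le C$. The lemma with $\xi'=\zeta+1$ and $\xi''=\zeta$, and the Cauchy--Schwarz inequality, give $Z_0^{\zeta+1}\ge\bP(\Omega)\ge t^{-C}$. By \eqref{ratio}, $\rho^\xi\ge t^{-C}w(\xi)$ for all $\xi\in\cG$.

\medskip\noindent\emph{Step 5: conclusion.}
Couple $\pi_0$ and $\pi_0'$ monotonically, and let $\zeta^-\le\zeta^+$ be the two fields on $\partial B$. By \eqref{W}, \eqref{G} and the last bound,
\[
P(\zeta^+\in\cG)=\pi'(\rho^\zeta;\cG)/\rho'\ge t^{-C}e^{-2s}W\,Q(\cG)/\rho'\ge t^{-C}e^{-2\epsilon K}.
\]
By \eqref{GD}, \eqref{green} and the failure of \eqref{goal},
\[
P(S_r(\zeta^-)>\alpha s)\le\pi(S_r-\varphi_0>\alpha s)/\rho\le Ce^{-2s}/\rho\le Ce^{-K}.
\]

Suppose that $\zeta^+\in\cG$ and $S_r(\zeta^-)\le\alpha s$. Take $\xi'=\zeta^+$ and $\xi''=\max(\zeta^-,\zeta^+-1)$. Then $\xi'-\xi''\ge(\zeta^+-\zeta^-)/(t^2+1)$, so $S_r(\xi'-\xi'')\ge t^{-2}$. Thus \eqref{sens} is a lower bound for $q^{\zeta^+}-q^{\zeta^-}$. In all other cases this difference is nonnegative.

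Now $q'$ is the mean of $q^{\zeta^+}$. Since $\eta>\eta'$, $q$ is at most the mean of $q^{\zeta^-}$. Therefore, for large $K_0$,
\[
q'-q\ge t^{-C}e^{-4\epsilon K}\big(t^{-C}e^{-2\epsilon K}-Ce^{-K}\big)\ge e^{-K/2}.
\]
This contradicts \eqref{qsmall}.\qed

\subsubsection{Proof of Lemma \ref{gauss}}
Under $\bP$, the fields $\Sigma$ and $D$ are independent. Moreover,
\[
\beta:=\bE(Y)=\bE(\bar D_0)=S_r(\xi'-\xi'')/g_r\in[t^{-3},1/g_r].
\]
Let $\tilde\bP$ be the law of $D$ biased by $Y/\beta$, and $\bP^\circ$ the law of $D$ with its mean removed. For a set $U$, let $\Psi_U$ be the probability, over $\Sigma$ alone, that $\Sigma>|D|/2$ on $U$. This is a function of $|D|$ on $U$.

Choose $0=j_0<\dots<j_m=s-\log t$, with $m\le C\log t$, such that
\[
j_{i+1}-j_i\le n_i:=\min\{1+j_i,\ s-j_{i+1}\}.
\]
A geometric progression from each end achieves this. Let $U_i=B_{e^{j_{i+1}}}\setminus B_{e^{j_i}}$ and $U_*=B\setminus B_{r/t}$. By FKG for $\Sigma$,
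\[
\bE(Y;\Omega)\ge\beta\,\tilde\bE\Big(\Psi_{U_*}\prod_i\Psi_{U_i}\Big).
\]
By Markov's inequality, it suffices to prove that
\begin{equation}\label{two}
\tilde\bP(\Psi_{U_*}<\tfrac12)\le\tfrac14,\qquad\tilde\bE|\log\Psi_{U_i}|\le C\quad\text{for all }i .
\end{equation}

\medskip\noindent\emph{The outer annulus.}
If $\varphi$ has law $\bP^\xi$, then $\varphi-\varphi_0G_B(\cdot,0)/g_r$ has law $\bP_0^\xi$. Except with probability $e^{-t}$, the subtracted term is at most $C\log t\le K/2$ on $U_*$. So \eqref{margin} gives $\bP(\Psi_{U_*}<\frac12)\le Cte^{-K}$. By Cauchy--Schwarz, the $\tilde\bP$-probability of this event is at most $Ct^3(te^{-K})^{1/2}\le\frac14$.

\medskip\noindent\emph{An inner annulus, without the bias.}
Fix $U=U_i$ and $n=n_i$. We have $\alpha s\le S_r(\xi)\le2t$ for $\xi=\xi',\xi''$. Harnack's estimate and the asymptotics of $G_B$ then give $\bE(\Sigma_z)\ge\alpha\log|z|-C$ on $U$.

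Let $\phi$ be the centred free field in $B\setminus\{0\}$. We claim that
\begin{equation}\label{shell}
P\big(\exists z\in U:\ \phi_z\le-\alpha\log|z|-x\sqrt n\big)\le Ce^{-cx}\qquad(x\ge1).
\end{equation}
For $z\in U$, put $j=\lceil\log|z|\rceil+1$; this index takes $O(n)$ values. The variables $S_{e^j}(\phi)$ have variance at most $C\min(1+j,s-j)\le Cn$, and their increments have variance at most $C|j-j'|$. By the inequalities of Dudley and Borell, one of them is below $-x\sqrt n/2$ with probability at most $Ce^{-cx^2}$.

The variance of $\phi_z-S_{e^j}(\phi)$ is at most $v(\varphi_z-S_{e^j})\le gj+C$, and at most $Ce^{2j}$ sites have index $j$. Chernoff's bound with parameter $\theta$ shows that some such difference is below $-\alpha\log|z|-x\sqrt n/2$ with probability at most $Cne^{-\theta x\sqrt n/2}$. This proves \eqref{shell}.

Let $\psi(z)=n^{-1/2}\min\{n,\ 1+\log|z|,\ s-\log|z|\}$ on $B\setminus\{0\}$, and $\psi=0$ elsewhere. Then $\psi=\sqrt n$ on $U$ and $\cE(\psi)\le C$.

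When $D$ has law $\bP^\circ$, both fields $\Sigma\pm D/2$ are distributed as $\bE(\Sigma)+\phi$. By \eqref{shell}, outside a set of $D$ of $\bP^\circ$-probability $Ce^{-cx}$, we have $\Sigma+x\psi>|D|/2$ on $U$ with conditional probability at least $\frac12$. For such $D$, applying \eqref{CM} to $\sqrt2\,\Sigma$ gives $\Psi_U\ge\frac14e^{-Cx^2}$. Hence
\begin{equation}\label{L2}
\bE^\circ\big(|\log\Psi_U|^2\big)\le C .
\end{equation}

\medskip\noindent\emph{Restoring the bias.}
Let $F\ge0$ be a function of $|D|$ on $U$, and let $r_i=e^{j_i}$. Conditioning on $D$ outside $B_{r_i}$ gives
\[
\beta\,\tilde\bE(F)=\bE(\bar D_0F)=\bE\big(S_{r_i}(D)F\big)/g_{r_i}.
\]
The mean of $D$ is $\beta a+H$, where $H$ is a difference of two nonnegative harmonic functions on $B$, both equal to $\beta g_r$ at $0$. So $H(0)=0$, and $|\nabla H|\le C\beta s/r$ on $B_{r/2}$.

Let $\omega$ equal $1$ for $\log|z|\le j_{i+1}+1$, and decrease linearly in $\log|z|$ to $0$ at $j_*=j_{i+1}+1+n/2$. Then $j_*\le s-1$, $j_*\le Cg_{r_i}$ and $s-j_*\ge(s-j_{i+1})/2-1$. Consequently,
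\[
\cE\big(\omega(\beta a+H)\big)\le C\beta^2\big(j_*^2/n+s^2e^{-2(s-j_*)}\big)\le C\beta^2g_{r_i}^2/n\le C .
\]
For the middle inequality, use $g_{r_i}\ge cs$ and $s-j_{i+1}\ge n$ if $j_{i+1}\ge s/2$, and use $s^2e^{-s/2}\le C$ otherwise.

On $\{\omega=1\}$, the law of $D$ is thus that of $\bP^\circ$ tilted by $e^{M-\bE^\circ(M^2)/2}$, where $M$ is linear in $D$ and $\bE^\circ(M^2)\le C\beta^2g_{r_i}^2/n\le C$. Since $S_{r_i}(D)F$ is odd in $D$, we may replace $e^M$ by $\sinh M$. H\"older's inequality under $\bP^\circ$ gives
\[
\bE\big(S_{r_i}(D)F\big)\le\|F\|_2\,\|S_{r_i}(D)\|_4\,\|\sinh M\|_4\le C\|F\|_2\cdot\sqrt n\cdot\beta g_{r_i}/\sqrt n .
\]
So $\tilde\bE(F)\le C\,\bE^\circ(F^2)^{1/2}$. With $F=|\log\Psi_U|$ and \eqref{L2}, this proves \eqref{two}. The lemma follows, and with it Proposition \ref{density} and Theorem \ref{thm3}.\qed

\end{document}
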